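# Maximal inequalities for stochastic convolutions with arbitrary semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $C_0$-semigroup $S$ on a superreflexive Banach space, in particular on $L_q$ with $1<q<\infty$, satisfies a maximal inequality for stochastic convolutions with jump noise, with some exponent $r>1$. On Hilbert spaces the exact range, in terms of $M=\limsup_{t\downarrow0}\|S(t)\|$, is $\frac1r>\frac12+\frac1\pi\arccos\frac1M$. We find the corresponding exact thresholds for stable noise and for Wiener noise. We also characterize the semigroups for which the maximal inequality, or path regularity, holds with a given exponent $r$: they are those that are quasi-contractive for an equivalent $r$-smooth norm. Even on a Hilbert space, this norm cannot always be chosen Hilbertian.

## 1. Introduction

### 1.1 The problem

Banach spaces are real and separable; complex spaces are regarded as real. Filtrations in continuous time satisfy the usual conditions. For $1<r\le2$, a norm is *$r$-smooth* if, for some $K_0$,
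$$|x+y|^r+|x-y|^r\le 2|x|^r+K_0|y|^r. \tag{1}$$
A space is *$r$-smoothable* if it has an equivalent $r$-smooth norm. By theorems of Enflo and Pisier [15], a space is superreflexive if and only if it has an equivalent uniformly convex norm, if and only if it is $r$-smoothable for some $r>1$.

For a $C_0$-semigroup $S$ put
$$M_T=\sup_{0\le t\le T}\|S(t)\|,\qquad m(S)=\limsup_{t\downarrow0}\|S(t)\|<\infty .$$
We call $S$ *quasi-contractive* for a norm $|\cdot|$ if $|S(t)x|\le e^{\omega t}|x|$ for some $\omega\ge0$.

Let $\mu$ be an integer-valued random measure on $(0,\infty)\times Z$ in the sense of [8], with compensator $\nu$, and let $\bar\mu=\mu-\nu$. Let $X$ be $r$-smoothable. For predictable $X$-valued $g$ with $\mathbb E\int\|g\|^r d\nu<\infty$, consider
$$u_g(t)=\int_{(0,t]\times Z}S(t-s)g(s,z)\,\bar\mu(ds,dz).$$
We say that $S$ has property $(\mathrm J_r)$ if every such $u_g$ has a càdlàg version and, for all $T<\infty$ and $r\le p<\infty$,
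$$\mathbb E\sup_{t\le T}\|u_g(t)\|^p\le C\,\mathbb E\Big(\int\|g\|^r d\nu\Big)^{p/r}+C\,\mathbb E\int\|g\|^p d\nu . \tag{2}$$
The integrals are over $(0,T]\times Z$, and $C$ is independent of $g$ and $\mu$.

### 1.2 Previously known results

For $S=I$, the process $u_g$ is a martingale and the theory is well developed. Two-sided predictable bounds in $L_q$ were obtained by Dirksen [5] for Poisson measures. General random measures are treated by Marinelli [12] and Dirksen–Yaroslavtsev [6], and UMD spaces by Yaroslavtsev [19]. Applications to evolution equations need bounds with a semigroup present, and then $u_g$ is no longer a martingale.

* **Quasi-contractive semigroups.** Maximal inequalities are known in Hilbert spaces [10, 7, 13]. For smooth Banach norms they are due to van Neerven–Zhu [14] for Wiener noise, and to Zhu–Brzeźniak–Hausenblas [20] and Zhu–Brzeźniak–Liu [21] for Poisson noise. Dilations also cover generators with a bounded $H^\infty$-calculus of angle less than $\pi/2$ [16, 17].
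* **Arbitrary semigroups, Wiener noise.** The factorization method of Da Prato–Kwapień–Zabczyk [4] gives continuous paths for integrands in $L^{2+\varepsilon}(0,T)$. The $L^2$ endpoint was a long-standing problem. Veraar and van Winden [18] recently gave counterexamples on Hilbert space. They also proved that a lower square function estimate is necessary but not sufficient for the maximal inequality, and that integrands with a deterministic $L^2$ majorant always give continuous paths.
* **Arbitrary semigroups, jump noise.** The analogue of (2) with $r=1$ is elementary. I know of no earlier result of this form with $r>1$, even on Hilbert space.

This leaves two questions: what is true for an arbitrary semigroup, and exactly which semigroups satisfy a given maximal inequality?

### 1.3 New results

**Theorem A (all semigroups).** *Let $X$ be superreflexive and $M\ge1$. There is $r=r(X,M)\in(1,2]$ such that every $C_0$-semigroup on $X$ with $m(S)\le M$ has $(\mathrm J_r)$.*

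Let $\mathcal S_M$ be the class of $C_0$-semigroups on Hilbert spaces with $m(S)\le M$, and put
$$\gamma(M)=\frac1\pi\arccos\frac1M\in[0,\tfrac12).$$

**Theorem B (exact thresholds).** *Let $M\ge1$.*

**(a)** *Let $1<r\le2$. Every $S\in\mathcal S_M$ has $(\mathrm J_r)$ if and only if $1/r>1/2+\gamma(M)$.*

**(b)** *Let $L$ be a real symmetric $\alpha$-stable Lévy process, $1<\alpha<2$. The process $\int_0^tS(t-s)g_s\,dL_s$ has a càdlàg version on $[0,T]$, for every $S\in\mathcal S_M$ and every predictable $g$ with $\int_0^T\|g_s\|^\alpha ds<\infty$ a.s., if and only if $1/\alpha>1/2+\gamma(M)$.*

**(c)** *Let $W$ be a cylindrical Wiener process and $\beta\ge0$. The process $\int_0^tS(t-s)G_s\,dW_s$ has a continuous version on $[0,T]$, for every $S\in\mathcal S_M$ and every predictable Hilbert–Schmidt-valued $G$ with*
$$\int_0^T\|G_s\|^2\log^\beta(e+\|G_s\|)\,ds<\infty\quad\text{a.s.},$$
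*if and only if $\beta>2\gamma(M)$.*

*One analytic semigroup in $\mathcal S_M$ gives all the counterexamples. In (b) and (c) their paths are almost surely unbounded.*

For $M=2$ the conditions read $r<6/5$, $\alpha<6/5$ and $\beta>2/3$. By (c), integrands in $L^2\log L$ give continuous paths for every $C_0$-semigroup on a Hilbert space, and no smaller power of the logarithm does. The case $M=1$, $\beta=0$ strengthens the counterexample of [18]: continuity can fail even when $\|S(t)\|\to1$ as $t\downarrow0$.

**Theorem C (characterization).** *Let $1<r\le2$ and let $S$ be a $C_0$-semigroup on an $r$-smoothable space $X$. The following are equivalent.*

1. *$S$ is quasi-contractive for an equivalent $r$-smooth norm.*
2. *$S$ has $(\mathrm J_r)$.*
3. *For the Poisson random measure on $(0,\infty)\times\mathbb R$ with Lebesgue intensity, and every predictable $g$ with $\mathbb E\int\|g\|^rd\nu<\infty$, the process $u_g$ is bounded on $\mathbb Q\cap[0,1]$ with positive probability.*

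*If $r=2$, they are also equivalent to each of the following.*

4. *For every cylindrical Wiener process $W$ and every predictable $G$ with values in the $\gamma$-radonifying operators and square integrable paths, $u(t)=\int_0^tS(t-s)G_s\,dW_s$ has a continuous version, and $\mathbb E\sup_{t\le T}\|u(t)\|^p\le C_{p,T}\,\mathbb E(\int_0^T\|G_s\|^2ds)^{p/2}$ for $0<p<\infty$.*
5. *For a real Brownian motion $W$ and every predictable $g\in L^2(\Omega\times(0,1);X)$, the process $\int_0^tS(t-s)g_s\,dW_s$ is bounded on $\mathbb Q\cap[0,1]$ with positive probability.*

The implication $1\Rightarrow4$ is the main theorem of [14], and $1\Rightarrow2$ is known for Poisson measures [21]. The converse implications are new.

**Theorem D.** *There is a bounded analytic semigroup on a Hilbert space which satisfies conditions 1–5 with $r=2$, but is not quasi-contractive for any equivalent Hilbert norm.*

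The main new idea is Lemma 4. At a random time, the successive pieces of a stochastic convolution form a basic sequence with constant almost $M_T$, up to a controlled error.

The other tools are classical in origin. The renorming and the splitting of increments by size follow Pisier [15], and Lemma 3 is a Burkholder–Gundy good-$\lambda$ argument. Lemma 5 uses ideas of Gurariĭ–Gurariĭ, James [9] and Helson–Szegő. The counterexamples use multipliers on Babenko's conditional bases, as does [18].

We write $\|\cdot\|_p$ for $L^p$ norms. Constants $c,C>0$ may change from line to line.

## 2. Walks and renorming

The first lemma is standard.

**Lemma 1.** *Let $|\cdot|$ be $r$-smooth, let $R_j$ be linear contractions, and let $d_j$ be martingale differences in $L^p$, where $r\le p<\infty$. Put $y_0=0$ and $y_j=R_jy_{j-1}+d_j$ for $j\le n$. Then*
$$\big\|\max_j|y_j|\big\|_p\le C(p,r,K_0)\,\Big\|\Big(\sum_j|d_j|^r\Big)^{1/r}\Big\|_p .$$

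*Proof.* The function $\psi=|\cdot|^r$ is $C^1$, with $|\psi'(x)|\le r|x|^{r-1}$. Convexity and (1) give $\psi(x+y)\le\psi(x)+\psi'(x)y+K_0|y|^r$. With $V=(\sum|d_j|^r)^{1/r}$ it follows that
$$|y_k|^r\le\sum_{j\le k}\psi'(R_jy_{j-1})d_j+K_0V^r .$$
Let $y^*=\max_j|y_j|$. The scalar Burkholder–Davis–Gundy inequality in $L^{p/r}$, the bound $(\sum|d_j|^2)^{1/2}\le V$, and Hölder's inequality give
$$\|y^*\|_p^r\le C\|y^*\|_p^{r-1}\|V\|_p+K_0\|V\|_p^r .$$
Young's inequality finishes the proof. ∎

Let $\varepsilon_1,\dots,\varepsilon_n$ be independent fair signs, $n\ge0$, and let $\mathcal G_j=\sigma(\varepsilon_1,\dots,\varepsilon_j)$. A *walk in $[0,T]$* consists of random vectors $v_1,\dots,v_n$ in $X$ and random times
$$0\le t_1\le\dots\le t_{n+1}=:\tau\le T,$$
where $v_j$ and $t_j$ are $\mathcal G_{j-1}$-measurable. Put
$$U_k=\sum_{j\le k}\varepsilon_jS(t_{k+1}-t_j)v_j,\qquad U=U_n,\qquad V_r=\Big(\sum_j\|v_j\|^r\Big)^{1/r}.$$
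We consider the inequality
$$\mathbb E\|U\|^r\le C_0\,\mathbb EV_r^r\qquad\text{for all walks in }[0,T]. \tag{3}$$

**Lemma 2.** *Let $1<r\le2$. If (3) holds for some $T>0$, then $S$ is quasi-contractive for an equivalent $r$-smooth norm. Conversely, such a norm gives (3) for every $T<\infty$.*

*Proof.* Assume (3). For $0\le s\le T$ define
$$F_s(x)=\sup\ \mathbb E\big[\|S(\tau)x+U\|^r-2C_0V_r^r\big],$$
the supremum being over all walks in $[0,s]$. The trivial walk and (3) give
$$\|x\|^r\le F_s(x)\le2M_T^r\|x\|^r .$$
The function $F_s$ is convex, satisfies $F_s(\lambda x)=|\lambda|^rF_s(x)$, and is nondecreasing in $s$. Delaying a walk by $t$ shows that $F_s(S(t)x)\le F_{s+t}(x)$ when $s+t\le T$.

Take two walks in $[0,s]$, padded with zero vectors to the same length. Form a new walk that makes the step $\varepsilon_1y$ at time $0$ and then follows the first or the second walk according to $\varepsilon_1$. Taking suprema over the two walks gives
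$$F_s(x+y)+F_s(x-y)\le2F_s(x)+4C_0\|y\|^r .$$
Hence $|x|=(\int_0^TF_s(x)\,ds)^{1/r}$ is an equivalent $r$-smooth norm. For $t\le T$,
$$|S(t)x|^r\le\int_t^TF_s(x)\,ds+\int_{T-t}^TF_s(S(t)x)\,ds\le\big(1+2M_T^{2r}t/T\big)|x|^r .$$
By the semigroup law, $S$ is quasi-contractive.

For the converse put $\tilde U_k=e^{-\omega t_{k+1}}U_k$. Then $|\tilde U_k|\le|\tilde U_{k-1}+\varepsilon_ke^{-\omega t_k}v_k|$. By (1), $\mathbb E|\tilde U_k|^r\le\mathbb E|\tilde U_{k-1}|^r+K_0\mathbb E|v_k|^r$. Summing over $k$ gives (3). ∎

**Lemma 3.** *Let $1<r\le2$, $M\ge M_T$ and $\delta=1/(18M^2)$. Suppose there is $\lambda\ge1$ such that $\mathbb P(\|U\|>\lambda)\le\delta$ for all walks in $[0,T]$ with $V_r\le1$. Then (3) holds.*

*Proof.* If $\sigma\le n$ is a stopping time, then $U_\sigma$ is the terminal value of the walk with vectors $v_j1_{\{j\le\sigma\}}$ and times $t_{j\wedge(\sigma+1)}$. The hypothesis therefore also holds with $U^*=\max_k\|U_k\|$ in place of $\|U\|$.

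Take any walk and any $s>0$. Let $\sigma$ be the first $k$ with $\|U_k\|>s$, or $\infty$ if there is none. Let $U'$ be the walk with the same times and with vectors
$$v_j\,1\Big\{\sigma<j,\ \sum_{i\le j}\|v_i\|^r\le(s/\lambda)^r\Big\}.$$
On $\{V_r\le s/\lambda\}$ we have, for $k\ge\sigma$,
$$U_k=S(t_{k+1}-t_\sigma)(U_{\sigma-1}+\varepsilon_\sigma v_\sigma)+U_k',$$
so $\|U_k\|\le2Ms+\|U'_k\|$. Apply the hypothesis to $U'$, conditionally on the signs up to $\sigma$. This gives
$$\mathbb P(U^*>3Ms)\le\delta\,\mathbb P(U^*>s)+\mathbb P(V_r>s/\lambda).$$
Integrate against $rs^{r-1}ds$. Since $U^*$ is bounded and $(3M)^{-r}\ge2\delta$, we obtain $\delta\,\mathbb E(U^*)^r\le\lambda^r\mathbb EV_r^r$. ∎

## 3. Proof of Theorem C

The implications $2\Rightarrow3$ and $4\Rightarrow5$ are immediate. Statement 4 for contraction semigroups in a 2-smooth norm is [14, Theorem 1.2], so $1\Rightarrow4$ follows by rescaling.

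### 3.1 Proof of $1\Rightarrow2$

Replace $S(t)$ by $e^{-\omega t}S(t)$ and $g$ by $e^{-\omega s}g$. We may then assume that $S$ is contractive for the $r$-smooth norm $|\cdot|$. Put $A_t=\int_{(0,t]\times Z}|g|\,d(\mu+\nu)$.

Assume first that $g$ and $A_T$ are bounded. Then $u=u_g$ is a pathwise Bochner integral and is càdlàg. Along a dyadic partition $(s_j)$ of $[0,T]$,
$$u(s_j)=S(s_j-s_{j-1})u(s_{j-1})+d_j,$$
where the $d_j$ are martingale differences with $|d_j|\le A_{s_j}-A_{s_{j-1}}$. Since $r>1$, as the mesh tends to zero we have the bounded convergence
$$\sum_j(A_{s_j}-A_{s_{j-1}})^r\longrightarrow\sum_{s\le T}(\Delta A_s)^r\le2\int|g|^rd(\mu+\nu).$$
The last inequality is Hölder's, as $(\mu+\nu)(\{s\}\times Z)\le2$. Lemma 1 now gives
$$\mathbb E\sup_{t\le T}|u(t)|^p\le C\,\mathbb E\Big(\int|g|^rd(\mu+\nu)\Big)^{p/r}.$$

Put $f=|g|^r$, $b=p/r$ and $N_t=\int_{(0,t]\times Z}f\,d\mu$. Then
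$$N_T^b=\int\big[(N_{s-}+f)^b-N_{s-}^b\big]d\mu\le C\int(N_{s-}^{b-1}f+f^b)\,d\mu .$$
Take expectations, replace $\mu$ by $\nu$, and use $N_{s-}\le N_T$ and Young's inequality. We get $\mathbb EN_T^b\le C\,\mathbb E(\int f\,d\nu)^b+C\,\mathbb E\int f^bd\nu$, which proves (2) in this case.

Now let the right side of (2) be finite. Replace $g$ by $g1_{\{1/k\le|g|\le k\}}$. The corresponding process $A$ is integrable and has bounded jumps, so stopping makes it bounded. By dominated convergence, integrands obtained in this way approximate $g$ in both terms on the right of (2). Their convolutions are therefore Cauchy in $L^p$ for the supremum norm. The limit is a càdlàg version of $u_g$ satisfying (2).

### 3.2 Proof of $3\Rightarrow1$ and $5\Rightarrow1$

Suppose that 1 fails, and let $\delta=1/(18M_1^2)$. By Lemmas 2 and 3, for each $k\ge1$ there is a walk in $[0,2^{-k-1}]$ with
$$V_r\le2^{-k},\qquad\mathbb P(\|U\|>k)>\delta .$$
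A walk takes finitely many values. By strong continuity we may round its times down to a fine rational grid and keep these properties.

We reproduce this walk with the given noise in the time interval $[2^{-k},2^{-k+1}]$. Let $h>0$ be rational with $nh\le2^{-k-1}$. Step $j$ uses the window $(b_j,b_j+h]$, where
$$b_j=2^{-k}+t_j+(j-1)h.$$
Here $t_j$ and $v_j$ are evaluated at the signs already produced. In this window define a scalar predictable integrand $\varphi_j$.

* In the Poisson case, $\varphi_j(s,z)=\operatorname{sgn}(z)1_{\{|z|\le h^{-2}\}}$ up to and including the first atom of $\mu$ with $|z|\le h^{-2}$, and zero afterwards.
* In the Brownian case, $\varphi_j(s)=1/h$ until $|W_s-W_{b_j}|$ reaches $h$, and zero afterwards.

Call the window successful if the atom, or the hitting time, occurs in it. Given success and the past, the stochastic integral of $\varphi_j$ is a fair sign, which we take as $\varepsilon_j$. After a failure we stop the construction. The probability that all $n$ windows succeed tends to $1$ as $h\to0$.

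Put $g^k=\sum_j\varphi_j\,S(s-b_j)v_j$. Given the past, the expectation of $\int|\varphi_j|^rd\nu$, respectively of $\int\varphi_j^2\,ds$, is at most $1$. Hence $\mathbb E\int\|g^k\|^r\le M_1^r2^{-kr}$.

If all windows succeed, the convolution $u^k$ of $g^k$ at the rational time $2^{-k}+\tau+nh$ equals
$$\sum_j\varepsilon_jS\big(\tau-t_j+(n-j+1)h\big)v_j .$$
This tends to $U$ as $h\to0$, uniformly in the signs. So for small $h$, with probability greater than $\delta$, $\|u^k\|$ exceeds $k$ at a rational point of $[2^{-k},2^{-k+1}]$.

These events are independent for different $k$, so almost surely infinitely many occur. The integrand $g=\sum_kg^k$ is admissible. Its convolution $u$ satisfies $u^k(t)=u(t)-S(t-2^{-k})u(2^{-k})$ on $[2^{-k},2^{-k+1}]$. Thus $u$ is almost surely unbounded on $\mathbb Q\cap[0,1]$, and 3, respectively 5, fails. ∎

## 4. A stochastic convolution at a random time

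Let $\Pi\subset[0,T]$ be finite and let $\tau$ be a $\Pi$-valued random variable. Let $\mathcal H_0\subset\dots\subset\mathcal H_n$ be $\sigma$-fields. For $t\in\Pi$ and $1\le j\le n$, let $\xi_j(t)$ be an $\mathcal H_j$-measurable random vector in $X$. Fix $q\in(1,2]$ and $B>0$. Assume that, for all $t\in\Pi$, $1\le j\le n$, $0\le i<n$ and $a\in\mathbb R^n$,
$$\xi_j(t)=S(t-\tau)\xi_j(\tau)\quad\text{on }\{\tau\le t\}, \tag{4}$$
$$\mathbb E\Big[\Big\|\sum_{j>i}a_j\xi_j(t)\Big\|^4\,\Big|\,\mathcal H_i\Big]\le B^4\|a\|_{\ell^q}^4 . \tag{5}$$
Hypothesis (5) concerns deterministic times only. The vectors $\xi_j(\tau)$ need not be adapted.

**Lemma 4.** *Under (4) and (5), for $0<\kappa<1$, $i\le n$ and $a\in\mathbb R^n$,*
$$\Big\|\sum_{j\le i}a_j\xi_j(\tau)\Big\|_2\le M_T\kappa^{-1/2}\Big\|\sum_{j\le n}a_j\xi_j(\tau)\Big\|_2+2(1-\kappa)^{-1/4}B\|a\|_{\ell^q}.$$

*Proof.* Put
$$f(t)=\sum_{j\le i}a_j\xi_j(t),\qquad e(t)=\sum_{j>i}a_j\xi_j(t),\qquad Y=\|f(\tau)+e(\tau)\| .$$
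By Minkowski's inequality it suffices to prove the estimate under a regular conditional distribution given $\mathcal H_i$. We may thus assume that $f$ is deterministic and that $\|e(t)\|_4\le B\|a\|_{\ell^q}$ for each $t\in\Pi$.

Enlarge the probability space so that $\tau=Q(R)$, where $R$ is uniform on $(0,1)$ and $Q$ is the nondecreasing quantile function of $\tau$. Let $y(s)=\mathbb E[Y\mid R=s]$.

Fix $s\in(0,1)$. On $\{R\le s\}$ we have $\tau\le Q(s)$, so (4) gives
$$\|f(Q(s))\|\le M_TY+\|e(Q(s))\| .$$
The left side is deterministic. Average over the event $\{\kappa s<R\le s\}$ and apply Hölder's inequality to the last term:
$$\|f(Q(s))\|\le\frac{M_T}{1-\kappa}\int_\kappa^1y(ws)\,dw+\big((1-\kappa)s\big)^{-1/4}B\|a\|_{\ell^q}.$$
Now take norms in $L^2((0,1),ds)$. The left side becomes $\|f(\tau)\|_2$. For $\kappa\le w\le1$ we have $\|y(w\,\cdot)\|_2\le\kappa^{-1/2}\|Y\|_2$. Finally, $\|s^{-1/4}\|_2=\sqrt2$. ∎

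Call vectors $y_1,\dots,y_n$ *$K$-basic* if $\|\sum_{j\le i}a_jy_j\|\le K\|\sum_{j\le n}a_jy_j\|$ for all $i$ and all $a\in\mathbb R^n$.

**Lemma 5.** *Let $y_1,\dots,y_n$ be $K$-basic in a Banach space $E$, with $K>1$.*

**(a)** *If $E$ is uniformly convex, then $\|\sum y_j\|\le2n^\chi\max\|y_j\|$, where $\chi\in(0,1)$ depends only on $K$ and the modulus of convexity.*

**(b)** *If $E$ is a Hilbert space, then $\|\sum y_j\|^2\le C_K\,n^{2\gamma(K)}\sum\|y_j\|^2$.*

*Proof.* (a) Let $x,y$ be the sums over two consecutive intervals of indices, scaled so that $\max(\|x\|,\|y\|)=1$. If $\|x\|\le1/2$, then $\|x+y\|\le3/2$. Otherwise $\|x-y\|\ge1/(2K)$, and uniform convexity applies. In both cases $\|x+y\|\le2^\chi$ for a fixed $\chi<1$. Pad the sequence with zeros to a length that is a power of two, and iterate.

(b) Discard zero vectors; the others are linearly independent. We may assume $n\ge2$. Complexify their span, which preserves the norms of the partial sum projections. Put $\theta=\arccos(1/K)$ and $\rho=\sin\theta$.

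Let $x\in\operatorname{span}(y_j)_{j\le i}$ and $y\in\operatorname{span}(y_j)_{j>i}$. Minimizing over $\lambda\in\mathbb C$ in $\|x\|\le K\|x+\lambda y\|$ gives
$$|\langle x,y\rangle|\le\rho\|x\|\|y\|. \tag{6}$$
Choose orthonormal bases $(e_j)$ and $(f_j)$ such that, for all $i$,
$$\operatorname{span}(e_j)_{j\le i}=\operatorname{span}(y_j)_{j\le i},\qquad\operatorname{span}(f_j)_{j>i}=\operatorname{span}(y_j)_{j>i}.$$

Arveson's distance formula [2] states that the distance of a matrix $(A_{kj})$ from the upper triangular matrices is the largest norm of its corners $(A_{kj})_{k>i\ge j}$. Apply it to $A_{kj}=\langle e_j,f_k\rangle$ and use (6). We obtain an operator $N$ with $\|N\|\le\rho$ and $\langle(I-N)e_j,f_k\rangle=0$ for $k>j$. Hence $\langle(I-N)y_j,y_k\rangle=0$ for $k>j$.

Define a polynomial of degree less than $n$ by
$$\phi(z)=\sum_{k\le j}\langle(I-N)y_j,y_k\rangle z^{j-k}.$$
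For $|z|=1$ and $y(z)=\sum z^jy_j$ we have $\phi(z)=\langle(I-N)y(z),y(z)\rangle$. Therefore
$$\big|\phi(z)-\|y(z)\|^2\big|\le\rho\|y(z)\|^2 .$$
So $\phi$ maps the unit circle into the closed convex sector $\{|\arg w|\le\theta\}$. By Poisson's formula it maps the disc into this sector. Since $\operatorname{Re}\phi(0)>0$, we have $\operatorname{Re}\phi>0$ in the open disc.

Thus $\phi^{\pi/(2\theta)}$ is holomorphic with nonnegative real part. The Herglotz representation gives
$$|\phi(z)|\le|\phi(0)|\Big(\frac{1+|z|}{1-|z|}\Big)^{2\theta/\pi}.$$
The maximum principle for $z^{n-1}\phi(1/z)$ gives $|\phi(1)|\le e\max_{|z|=1-1/n}|\phi(z)|$. Since $|\phi(0)|\le2\sum\|y_j\|^2$, we conclude that
$$(1-\rho)\Big\|\sum y_j\Big\|^2\le|\phi(1)|\le2e\,(2n)^{2\theta/\pi}\sum\|y_j\|^2 .\qquad∎$$

**Proposition 6.** *Assume (4) and (5), and let $K>M_T$.*

**(a)** *If $X$ is uniformly convex, there is $\chi=\chi(X,q,K)<1$ such that*
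$$\Big\|\sum_j\xi_j(\tau)\Big\|_2\le Cn^\chi\big(\max_j\|\xi_j(\tau)\|_2+B\big).$$

**(b)** *If $X$ is a Hilbert space and $q=2$, then*
$$\Big\|\sum_j\xi_j(\tau)\Big\|_2^2\le Cn^{2\gamma(K)}\Big(\sum_j\|\xi_j(\tau)\|_2^2+nB^2\Big).$$
*In particular, (a) then holds with $\chi=\frac12+\gamma(K)$.*

*In both parts, $C$ depends only on $K$ and $M_T$.*

*Proof.* Choose $\kappa<1$ with $K_1=M_T\kappa^{-1/2}<K$, and let $\Lambda=2(1-\kappa)^{-1/4}/(K-K_1)$. With $(e_j)$ the unit vectors of $\ell^q$, put
$$y_j=(\xi_j(\tau),\Lambda Be_j)\in E=L^2(\Omega;X)\oplus_2\ell^q .$$
For $a\in\mathbb R^n$ let $P=\|\sum a_j\xi_j(\tau)\|_2$ and $P'=\Lambda B\|a\|_{\ell^q}$. Lemma 4 gives
$$\Big\|\sum_{j\le i}a_jy_j\Big\|\le\big|(K_1P+(K-K_1)P',\,P')\big|_{\mathbb R^2}\le K\,|(P,P')|_{\mathbb R^2}.$$
So $(y_j)$ is $K$-basic. In case (a), $E$ is uniformly convex, with a lower bound on its modulus that does not depend on $\Omega$ (Day's theorem). In case (b), $E$ is a Hilbert space. Apply Lemma 5. ∎

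## 5. The positive results

### 5.1 Theorem A and sufficiency in Theorem B(a)

Let $X$ be superreflexive. It is $q$-smoothable for some $q\in(1,2]$. We may assume that its norm is uniformly convex, since renorming changes $M$ by a factor depending only on $X$. In the Hilbert case keep the given norm and take $q=2$.

Fix $K>M$, choose $T>0$ with $M_T<K$, and let $\chi$ be as in Proposition 6. We prove (3) for every $r\in(1,2]$ with $r\chi<1$.

Take a walk in $[0,T]$ with $V_r\le1$. For $k\ge0$, let $U^{(k)}$ be the part of $U$ coming from the indices $j$ with
$$2^{-k-1}<\|v_j\|\le2^{-k}.$$
There are at most $n_k=\lceil2^{(k+1)r}\rceil$ such indices. List them increasingly as $\sigma_1,\sigma_2,\dots$, with $\sigma_i=\infty$ once they are exhausted, and put $\sigma_0=0$. For $i\le n_k$ and $t$ in the range of $\tau$, define
$$\xi_i(t)=\sum_{j\le n}1_{\{\sigma_i=j,\ t_j\le t\}}\,\varepsilon_jS(t-t_j)v_j,\qquad\mathcal H_i=\mathcal G_{\sigma_i\wedge n}.$$

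Condition (4) holds because all $t_j\le\tau$. Since $\{\sigma_i=j\}\in\mathcal G_{j-1}$, for fixed $t$ the $\xi_i(t)$ are martingale differences for $(\mathcal H_i)$. They are bounded by $M_T2^{-k}$. Apply Lemma 1 conditionally, in a $q$-smooth norm, with $R_j=I$ and $p=4$. This gives (5) with $B=C2^{-k}$.

Proposition 6 now yields
$$\|U^{(k)}\|_2\le C2^{-k}n_k^\chi\le C2^{-k(1-r\chi)}.$$
Summing over $k$ gives $\|U\|_2\le C$, uniformly over these walks. Chebyshev's inequality and Lemma 3 give (3). Lemma 2 and Theorem C then give $(\mathrm J_r)$.

Taking $K=M+1$ proves Theorem A. In the Hilbert case $\chi=\frac12+\gamma(K)$, and letting $K\downarrow M$ proves sufficiency in Theorem B(a). ∎

The proof has a deterministic consequence.

**Corollary 7.** *Every bounded $C_0$-semigroup, and every power-bounded operator, on a superreflexive space is contractive for some equivalent uniformly smooth norm. It is also contractive for some equivalent uniformly convex norm.*

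*Proof.* The proof of (3) used only the semigroup law and the bound $M_T$. It therefore applies with $T=\infty$, and also to integer times. In Lemma 2 use the norm $F_\infty^{1/r}$, which satisfies $F_\infty(S(t)x)\le F_\infty(x)$. For the second assertion, apply the first to the adjoint and take the dual norm. ∎

Such renormings were known for bounded groups [3] and, under functional calculus assumptions, for analytic semigroups and Ritt operators [1].

### 5.2 Sufficiency in Theorem B(b)

Choose $r>\alpha$ with $1/r>1/2+\gamma(M)$. By stopping, assume that $\int_0^T\|g_s\|^\alpha ds$ is bounded. The jump measure of $L$ has compensator $\nu=c|z|^{-1-\alpha}ds\,dz$, and the convolution is $u_f$ with $f(s,z)=zg_s$. Since $1<\alpha<r$,
$$\int\|f\|^r1_{\{\|f\|\le1\}}\,d\nu+\int\|f\|1_{\{\|f\|>1\}}\,d\nu=C\int_0^T\|g_s\|^\alpha ds .$$
The convolution of $f1_{\{\|f\|\le1\}}$ has a càdlàg version by $(\mathrm J_r)$. The convolution of $f1_{\{\|f\|>1\}}$ is a pathwise Bochner integral and is càdlàg. ∎

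### 5.3 Sufficiency in Theorem B(c)

Choose $K>M$ with $\beta>2\gamma(K)$. By splitting the time interval, we may assume $T\le1$ and $M_T<K$. Write $u(t)=\int_0^tS(t-s)G_s\,dW_s$. We use two standard facts.

* A continuous Hilbert-valued martingale $N$, starting at $0$ and with quadratic variation at most $v$, satisfies $\mathbb E\exp(c\|N_T\|^2/v)\le2$ for an absolute constant $c>0$.
* By factorization [4], if $G$ is bounded then $u$ has a continuous version, and for $I=[b,b+h]\subset[0,T]$,
$$\mathbb E\sup_{t\in I}\Big\|\int_b^tS(t-s)G_s\,dW_s\Big\|^4\le Ch\,\mathbb E\int_I\|G_s\|^4ds. \tag{7}$$

**Claim.** *If $A\ge2$, $\|G\|^2\le A$ and $\int_0^T\|G_s\|^2ds\le1$, then*
$$\mathbb E\sup_{t\le T}\|u(t)\|\le C(\log A)^{\gamma(K)}.$$

Let $\Pi$ be the grid dividing $[0,T]$ into $\lceil A^2\rceil$ equal intervals. Summing (7) over these intervals gives
$$\mathbb E\sup_{t\le T}\|u(t)\|\le M_T\,\mathbb E\max_{t\in\Pi}\|u(t)\|+C. \tag{8}$$
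Fix $\lambda>0$. Let $\tau$ be the first point of $\Pi$ at which $\|u\|>\lambda$, or $T$ if there is none.

Put $n=\lceil\log|\Pi|\rceil$, $\sigma_0=0$ and $\sigma_n=T$. For $0<j<n$ let $\sigma_j=T\wedge\inf\{t:\int_0^t\|G_s\|^2ds\ge j/n\}$. Define
$$\xi_j(t)=\int_0^T1_{(\sigma_{j-1},\sigma_j]}(s)\,1_{\{s\le t\wedge\tau\}}\,S(t-s)G_s\,dW_s,\qquad\mathcal H_j=\mathcal F_{\sigma_j}.$$
Then (4) holds and $\sum_j\xi_j(\tau)=u(\tau)$. For fixed $t$, the $\xi_j(t)$ are successive increments of a continuous martingale, each with quadratic variation at most $M_T^2/n$. Hence (5) holds with $q=2$ and $B=Cn^{-1/2}$. Moreover,
$$\mathbb E\big[\exp(cn\|\xi_j(t)\|^2)\mid\mathcal H_{j-1}\big]\le2 .$$
Iterating this bound, summing over $t\in\Pi$, and using Jensen's inequality gives
$$\sum_j\|\xi_j(\tau)\|_2^2\le\mathbb E\max_{t\in\Pi}\sum_j\|\xi_j(t)\|^2\le\frac{\log(2^n|\Pi|)}{cn}\le C .$$
By Proposition 6(b),
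$$\lambda^2\,\mathbb P\big(\max_{t\in\Pi}\|u(t)\|>\lambda\big)\le\|u(\tau)\|_2^2\le Cn^{2\gamma(K)},$$
with $C$ independent of $\lambda$. Integrating the tail and using (8) proves the claim.

For general $G$, stopping and scaling reduce us to the case $\int_0^T\|G_s\|^2\log^\beta(e+\|G_s\|)\,ds\le1$. For $k\ge0$ put
$$G^k=G\,1\{2^k\le\log(e+\|G\|)<2^{k+1}\}.$$
The claim applies to $2^{k\beta/2}G^k$ with $A=2^{k\beta}\exp(2^{k+2})$. So the continuous convolution $u^k$ of $G^k$ satisfies
$$\mathbb E\sup_{t\le T}\|u^k(t)\|\le C2^{k(\gamma(K)-\beta/2)}.$$
Thus $\sum_ku^k$ converges uniformly almost surely, and its sum is a continuous version of $u$. ∎

## 6. Necessity in Theorem B

By rescaling time we may take $T=1$. Put $\gamma=\gamma(M)$. Choose $\gamma_k\in(\gamma,\frac12)$ decreasing to $\gamma$, and integers $n_k\ge k$ with
$$n_k^{\gamma_k-\gamma}\ge4^k. \tag{9}$$

### 6.1 The semigroup

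Let $\theta_k=\pi\gamma_k$ and $w_k(\vartheta)=|1-e^{i\vartheta}|^{-2\gamma_k}$. Let $H_k$ be the real span of $x_j=e^{ij\vartheta}$, $1\le j\le n_k$, in $L^2((-\pi,\pi),w_k\,d\vartheta)$. Since $w_k\le1+w_1$, the norms $\|x_j\|$ are bounded uniformly in $j$ and $k$.

The function $\phi_k(z)=\cos\theta_k\,(1-z)^{-2\gamma_k}$ belongs to the Hardy space $H^1$. On the circle its modulus is $w_k\cos\theta_k$ and its argument lies in $[-\theta_k,\theta_k]$. Hence $|w_k-\phi_k|\le w_k\sin\theta_k$.

If $x\in\operatorname{span}(x_j)_{j\le l}$ and $y\in\operatorname{span}(x_j)_{j>l}$, then $\int y\bar x\phi_k\,d\vartheta=0$. It follows that $|\langle x,y\rangle|\le\sin\theta_k\|x\|\|y\|$. So the partial sum projections of $(x_j)$ have norm at most $1/\cos\theta_k$.

On $H_k$ put $h_j=2^{-k-j-1}$ and $S_k(t)x_j=e^{-t/h_j}x_j$. By summation by parts, $S_k(t)$ is a convex combination of $0$ and the partial sum projections. Hence $\|S_k(t)\|\le1/\cos\theta_k$, and these bounds decrease to $M$.

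Let $S=\bigoplus_kS_k$ on the Hilbert sum of the $H_k$. This is a bounded $C_0$-semigroup. Each $H_k$ is finite dimensional, so $\|S_k(t)\|\to1$ as $t\to0$. Therefore $m(S)\le M$. The sequences $j\mapsto(t/h_j)e^{-t/h_j}$ are uniformly bounded and have uniformly bounded variation. Thus $\sup_{t>0}\|tS'(t)\|<\infty$, and $S$ is analytic.

### 6.2 Waiting after negative increments

Fix $k$ and write $n=n_k$. Let $\eta_1,\dots,\eta_n$ be independent copies of a symmetric random variable $\eta\not\equiv0$, with $\eta\in L^p$ for some $p>1$. Define
$$s_0=0,\qquad t_j=s_{j-1}+h_j,\qquad s_j=t_j+h_j1_{\{\eta_j<0\}},\qquad\tau=s_n\le2^{-k},$$
and let $U=\sum_j\eta_jS_k(\tau-t_j)x_j$. We claim that
$$\mathbb P\big(\|U\|\ge cn^{1/2+\gamma_k}\big)\ge c, \tag{10}$$
where $c>0$ depends only on the law of $\eta$.

The coefficient of $x_j$ in $U$ is
$$\eta_j\,e^{-1_{\{\eta_j<0\}}}\;e^{-(\tau-s_j)/h_j}.$$
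The last factor is independent of $\eta_j$. It is at least $e^{-2}$, because $\tau-s_j\le2\sum_{i>j}h_i\le2h_j$. So the coefficient has mean at least $e^{-2}(1-e^{-1})\mathbb E\eta^+>0$.

Let $\ell(x)=n\operatorname{Re}\int_0^{1/n}x(\vartheta)\,d\vartheta$. Then $\frac12\le\ell(x_j)\le1$. By Cauchy–Schwarz, $|\ell(x)|\le n^{1/2-\gamma_k}\|x\|$.

We have $\mathbb E\ell(U)\ge c_0n$ for some $c_0>0$, and $\|\ell(U)\|_p\le n\|\eta\|_p$. By Hölder's inequality, $\mathbb P(\ell(U)\ge c_0n/2)$ is bounded below independently of $n$ and $k$. This proves (10).

### 6.3 The counterexamples

**(a)** Let the $\eta_j$ be fair signs. The construction is then a walk in $[0,1]$ with $V_r^r\le Cn_k$. If $1/r\le1/2+\gamma$, then (9) and (10) give
$$\mathbb E\|U\|^r\ge c\,4^{kr}n_k .$$
So (3) fails for $T=1$. By Lemma 2 and Theorem C, $(\mathrm J_r)$ fails.

**(b) and (c)** Let $L$ be real and symmetric $\alpha$-stable with $1<\alpha\le2$, where $\alpha=2$ means Brownian motion. Put
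$$a_k=2^kn_k^{-1/2-\gamma_k}\le2^{-k}n_k^{-1/2-\gamma}.$$
On $(2^{-k},2^{-k+1}]$ define recursively, with $s_j$ and $t_j$ as above,
$$g(2^{-k}+s)=a_kh_j^{-1/\alpha}x_j\in H_k\quad\text{for }s\in(s_{j-1},t_j],$$
$$\eta_j=h_j^{-1/\alpha}\int_{s_{j-1}}^{t_j}e^{-(t_j-s)/h_j}\,dL_{2^{-k}+s}.$$
Set $g=0$ at all other times. Then $g$ is predictable. By the strong Markov property and scaling, the $\eta_j$ are independent copies of $\int_0^1e^{s-1}dL_s$, which lies in $L^p$ for $1<p<\alpha$.

At the rational time $2^{-k}+\tau$, the $H_k$-component of the convolution equals $a_kU$. By (10), its norm is at least $c2^k$ with probability at least $c$. These events are independent for different $k$. So the convolution is almost surely unbounded on $\mathbb Q\cap[0,1]$.

It remains to check integrability. If $1/\alpha\le1/2+\gamma$, then
$$\int_0^1\|g_s\|^\alpha ds\le C\sum_ka_k^\alpha n_k\le C\sum_k2^{-k\alpha}<\infty .$$
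If $\alpha=2$ and $0\le\beta\le2\gamma$, then $\log(e+\|g\|)\le Cn_k$ on the $k$-th interval. Hence
$$\int_0^1\|g_s\|^2\log^\beta(e+\|g_s\|)\,ds\le C\sum_ka_k^2n_k^{1+\beta}\le C\sum_k4^{-k}<\infty .$$
This completes the proof of Theorem B. ∎

## 7. Proof of Theorem D

Let $E_l$ be the conditional expectation on $L^2(0,1)$ with respect to the dyadic intervals of length $2^{-l}$. Put $\Delta_0=E_0$ and $\Delta_l=E_l-E_{l-1}$. Let $H$ be the Hilbert space of functions with
$$\|f\|_H^2=\sum_{l\ge0}2^{l/2}\|\Delta_lf\|_2^2<\infty .$$
A direct computation gives $\|1_I\|_H^2\asymp|I|^{1/2}$ for dyadic intervals $I$.

**Step 1: a deterministic estimate.** Let $f_0=0$ and $f_1,\dots,f_n\in H$. Let $\mathcal V_l(x)$ be the 3-variation of the scalar sequence $j\mapsto\Delta_lf_j(x)$:
$$\mathcal V_l(x)=\sup_{j_0<j_1<\cdots}\Big(\sum_i|\Delta_lf_{j_{i+1}}(x)-\Delta_lf_{j_i}(x)|^3\Big)^{1/3}.$$
We show that for every monotone $\kappa:(0,1)\to\{0,\dots,n\}$, the function $F(x)=f_{\kappa(x)}(x)$ satisfies
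$$\|F\|_H^2\le C\sum_l2^{l/2}\|\mathcal V_l\|_2^2. \tag{11}$$

Write $F=\sum_lF_l$ with $F_l(x)=(\Delta_lf_{\kappa(x)})(x)$, and put $b_l=\|\mathcal V_l\|_2$. Then $\|F_l\|_2\le b_l$.

On a dyadic interval of length $2^{-l}$, the function $\mathcal V_l$ is constant and bounds the 3-variation of $F_l$. Let $m\ge l$. By Hölder's inequality, the squared oscillations of $F_l$ on the $2^{m-l}$ dyadic subintervals of length $2^{-m}$ sum to at most $2^{(m-l)/3}\mathcal V_l^2$. Hence $\|F_l-E_mF_l\|_2\le2^{-(m-l)/3}b_l$. Therefore
$$2^{m/4}\|\Delta_mF\|_2\le\sum_{l\ge m}2^{-(l-m)/4}\,2^{l/4}b_l+2\sum_{l<m}2^{-(m-l)/12}\,2^{l/4}b_l .$$
Young's convolution inequality gives (11).

With $n=1$, (11) shows that the multiplications by $1_{(c,1)}$ are uniformly bounded on $H$. By averaging, every function of bounded variation is a multiplier on $H$, with norm controlled by its supremum plus its variation.

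**Step 2: the semigroup.** For $k\ge1$, divide $I_k=(2^{-k},2^{-k+1}]$ into $2^k$ equal intervals. Enumerate all these intervals from right to left as $J_1,J_2,\dots$. Put $a(x)=100^i$ on $J_i$, and $S(t)f=e^{-ta}f$.

By Step 1, $S$ is bounded on $H$. Its orbits are continuous in $L^2(0,1)$, hence weakly continuous in $H$, so $S$ is a $C_0$-semigroup. It is analytic, because the functions $ta\,e^{-ta}$ are uniformly bounded and have uniformly bounded variation.

**Step 3: the maximal inequality.** Take a walk and let $f_j=\sum_{i\le j}\varepsilon_iv_i$. Then
$$U(x)=\int_0^\infty e^{-\zeta}\big(f_n(x)-f_{\kappa_\zeta(x)}(x)\big)\,d\zeta,\qquad\kappa_\zeta(x)=\#\{j\le n:a(x)(\tau-t_j)\ge\zeta\}.$$
Each $\kappa_\zeta$ is monotone, so (11) gives $\|U\|_H^2\le C\sum_l2^{l/2}\|\mathcal V_l\|_2^2$ for every choice of the signs.

For fixed $x$, the sequence $j\mapsto\Delta_lf_j(x)$ is a real martingale. Lépingle's inequality [11] gives $\mathbb E\mathcal V_l(x)^2\le C\,\mathbb E|\Delta_lf_n(x)|^2$. Hence
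$$\mathbb E\|U\|_H^2\le C\,\mathbb E\|f_n\|_H^2=C\,\mathbb EV_2^2 .$$
By Lemma 2 and Theorem C, conditions 1–5 hold with $r=2$.

**Step 4: no Hilbert norm works.** Suppose that $|S(t)f|\le e^{\omega t}|f|$ for an equivalent Hilbert norm with inner product $(\cdot,\cdot)$. Put $y_i=1_{J_i}$ and $\lambda_i=100^i+\omega$.

Differentiating at $t=0$ on finite linear combinations of the $y_i$ shows that the matrix $\big((\lambda_i+\lambda_j)(y_i,y_j)\big)$ is positive semidefinite. For all sufficiently large $i\ne j$ it follows that
$$|(y_i,y_j)|\le\frac{2\sqrt{\lambda_i\lambda_j}}{\lambda_i+\lambda_j}|y_i||y_j|\le3\cdot10^{-|i-j|}|y_i||y_j| .$$
Since $\sum_{j\ne i}3\cdot10^{-|i-j|}\le2/3$, for large $k$ we get
$$|1_{I_k}|^2\ge\frac13\sum_{J_i\subset I_k}|y_i|^2 .$$
The left side is of order $2^{-k/2}$. The right side is of order $2^k\cdot2^{-k}=1$. This is a contradiction. ∎

## References

1. C. Arhancet, S. Fackler, C. Le Merdy, *Isometric dilations and $H^\infty$ calculus for bounded analytic semigroups and Ritt operators*, arXiv:1504.00471.
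2. W. Arveson, *Interpolation problems in nest algebras*, J. Funct. Anal. 20 (1975).
3. U. Bader, A. Furman, T. Gelander, N. Monod, *Property (T) and rigidity for actions on Banach spaces*, Acta Math. 198 (2007).
4. G. Da Prato, S. Kwapień, J. Zabczyk, *Regularity of solutions of linear stochastic equations in Hilbert spaces*, Stochastics 23 (1987).
5. S. Dirksen, *Itô isomorphisms for $L^p$-valued Poisson stochastic integrals*, Ann. Probab. 42 (2014).
6. S. Dirksen, I. Yaroslavtsev, *$L^q$-valued Burkholder–Rosenthal inequalities and sharp estimates for stochastic integrals*, arXiv:1707.00109.
7. E. Hausenblas, J. Seidler, *Stochastic convolutions driven by martingales: maximal inequalities and exponential integrability*, Stoch. Anal. Appl. 26 (2008).
8. J. Jacod, A. N. Shiryaev, *Limit Theorems for Stochastic Processes*, 2nd ed., Springer, 2003, Section II.1.
9. R. C. James, *Super-reflexive spaces with bases*, Pacific J. Math. 41 (1972).
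10. P. Kotelenez, *A submartingale type inequality with applications to stochastic evolution equations*, Stochastics 8 (1982).
11. D. Lépingle, *La variation d'ordre $p$ des semi-martingales*, Z. Wahrsch. Verw. Gebiete 36 (1976).
12. C. Marinelli, *On maximal inequalities for purely discontinuous $L_q$-valued martingales*, arXiv preprint, 2013.
13. C. Marinelli, C. Prévôt, M. Röckner, *Regular dependence on initial data for stochastic evolution equations with multiplicative Poisson noise*, J. Funct. Anal. 258 (2010).
14. J. van Neerven, J. Zhu, *A maximal inequality for stochastic convolutions in 2-smooth Banach spaces*, arXiv:1105.4720.
15. G. Pisier, *Martingales with values in uniformly convex spaces*, Israel J. Math. 20 (1975).
16. J. Seidler, *Exponential estimates for stochastic convolutions in 2-smooth Banach spaces*, Electron. J. Probab. 15 (2010).
17. M. Veraar, L. Weis, *A note on maximal estimates for stochastic convolutions*, Czechoslovak Math. J. 61 (2011).
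18. M. Veraar, J. van Winden, *No free lunch for continuity of stochastic convolutions*, arXiv:2609.12688.
19. I. Yaroslavtsev, *Burkholder–Davis–Gundy inequalities in UMD Banach spaces*, arXiv:1807.05573.
20. J. Zhu, Z. Brzeźniak, E. Hausenblas, *Maximal inequalities for stochastic convolutions driven by compensated Poisson random measures in Banach spaces*, arXiv:1005.1600.
21. J. Zhu, Z. Brzeźniak, W. Liu, *Maximal inequalities and exponential estimates for stochastic convolutions driven by Lévy-type processes in Banach spaces with application to stochastic quasi-geostrophic equations*, arXiv:1907.11867.
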